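\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Ee}{\mathbb{E}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Zz}{\mathbb{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Prob}{Prob}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[A sharp sixth moment for twisted cusp forms]{A sharp sixth moment for twisted cusp forms with smooth moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a cusp form of level one and let $q$ be smooth and squarefree. We prove an optimal bound for the sixth moment of $\sum_{n\le q}\lambda_f(n)\chi(n)e(n\alpha)$ over $\chi$ and $\alpha$. The single point $\alpha=0$ already yields the cuspidal version of Nunes's twelfth moment. For almost all such $q$, the method also gives the optimal bound for the $L^6$ norm of every twisted newform $f\otimes\chi$.
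\end{abstract}

\maketitle

\section{Introduction}

Heath-Brown's estimate \cite{HB1}
\begin{equation}\label{HB}
\int_T^{2T}|\zeta(1/2+it)|^{12}\,dt\ll T^{2+\epsilon}
\end{equation}
is a moment bound strong enough to imply the Weyl bound $\zeta(1/2+it)\ll t^{1/6+\epsilon}$. Jutila \cite{Ju} proved the same estimate with $\zeta^2$ replaced by the $L$-function of a cusp form. Nunes \cite{Nu} moved \eqref{HB} to the conductor aspect. Call $q$ \emph{$y$-smooth} if all its prime factors are at most $y$. He showed that
\begin{equation}\label{Nunes}
\sum_{\chi\bmod q}|L(1/2,\chi)|^{12}\ll q^{2+O(\delta)}
\end{equation}
whenever $q$ is squarefree and $q^\delta$-smooth. Mili\'cevi\'c and White \cite{MW} treated prime powers.

None of these bounds is of the true order, since the right-hand side is the square of the size of the family. Small power savings were recently obtained by de Faveri and Pandey \cite{dFP} for $\zeta$, and by Miao and Zhang \cite{MZ} for prime power moduli. The proof of the Riemann hypothesis for Dirichlet $L$-functions announced in November 2026 (see \cite{Ba}) gives the correct exponent in \eqref{HB} and \eqref{Nunes}. It does not apply to cusp forms.

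In this paper we show that the bound $q^2$ continues to hold in a family with $q^2$ members, where it is the truth. Throughout, $f$ is a fixed Hecke cusp form for $\Gamma=\mathrm{SL}_2(\Zz)$, holomorphic or Maass, with normalized Hecke eigenvalues $\lambda(n)$. Implied constants may depend on $f$, $\delta$ and $\epsilon$, while the constant in $O(\delta)$ is absolute. A star restricts a sum to primitive characters.

\begin{thm}\label{main}
Let $q$ be squarefree and $q^\delta$-smooth. For $1\le N\le q^{1+\delta}$ we have
$$
\sideset{}{^*}\sum_{\chi\bmod q}\int_0^1\Big|\sum_{n\le N}\lambda(n)\chi(n)e(n\alpha)\Big|^6d\alpha\ll q^{2+O(\delta)}N^2 .
$$
\end{thm}

For $N=q$ this is square-root cancellation on average, and it is best possible apart from the factor $q^{O(\delta)}$. Orthogonality alone reaches only the fourth moment of these sums. Keeping one value of $\alpha$ for each $\chi$, we get a maximal form of the cuspidal analogue of \eqref{Nunes}.

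\begin{cor}\label{corL}
Under the same assumptions,
$$
\sideset{}{^*}\sum_{\chi\bmod q}\sup_\alpha\Big|\sum_{n\le N}\lambda(n)\chi(n)e(n\alpha)\Big|^6\ll q^{2+O(\delta)}N^3,
\qquad
\sideset{}{^*}\sum_{\chi\bmod q}|L(1/2,f\otimes\chi)|^6\ll q^{2+O(\delta)}.
$$
\end{cor}

The case $N=q$ of Theorem \ref{main} bounds the newform $f\otimes\chi$ in $L^6$ along a horocycle, on average over $\chi$. If we integrate over the whole surface, no average over $\chi$ is needed. Let $f_\chi$ denote $f\otimes\chi$, multiplied by $(\Im z)^{\kappa/2}$ if $f$ has weight $\kappa$. Let $\|\cdot\|_r$ be the $L^r$ norm for the invariant probability measure on $\Gamma_0(q^2)\backslash\Hh$. Finally, let $\theta\le 7/64$ be an admissible exponent towards the Ramanujan conjecture for $\mathrm{GL}_2$ over $\mathbb Q$; by \cite{KS} we may take $\theta=7/64$.

\begin{thm}\label{Lr}
Let $q$ be squarefree and $q^\delta$-smooth. The bound
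$$
\|f_\chi\|_r\ll q^{O(\delta)}\|f_\chi\|_2
$$
holds for every primitive $\chi$ modulo $q$ in each of the following cases:
\begin{enumerate}[(a)]
\item $r=6-4\theta$, and so unconditionally $r=89/16$;
\item $r=6$, provided $q$ lies outside a set having $O(Q^{1-\delta/2})$ elements up to $Q$.
\end{enumerate}
\end{thm}

The squarefree $q^\delta$-smooth numbers have positive density, so (b) covers almost all of them. The simplest instance of our method concerns ordinary character sums.

\begin{thm}\label{GL1}
Let $q$ be squarefree and $q^\delta$-smooth, and let $\chi$ be primitive modulo $q$. For $1\le N\le q$ we have
$$
\frac1{q^2}\sum_{a,b\bmod q}\Big|\sum_{n\le N}\chi(n+a)e\Big(\frac{bn}q\Big)\Big|^6\ll q^{O(\delta)}N^3 .
$$
\end{thm}

\subsection{Remarks}

\begin{enumerate}[(i)]
\item Theorem \ref{Lr} is a conductor aspect case of the conjecture of Iwaniec and Sarnak \cite{IS} on $L^r$ norms. The exponent $r=4$ is related to triple product $L$-functions and has been much studied; see for instance \cite{BuK,HK}. We know of no optimal bound in the literature with $r>4$ for individual newforms of growing level.

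\item Theorem \ref{GL1} is optimal for every $N$. Expanding the sixth power and applying Weil's bound gives it only for $N\le q^{1/4}$. It has the same strength as Heath-Brown's exponent $1/6$ for smooth moduli \cite{HB2}. The sums in Theorems \ref{main} and \ref{GL1} have no Euler product, and we do not know how to deduce either theorem from a Riemann hypothesis.

\item We fall short of $r=6$ for \emph{every} smooth $q$ in Theorem \ref{Lr}, unless the Ramanujan conjecture is assumed. Theorem \ref{main} is unconditional, but we claim that it is optimal only for $N$ close to $q$. We prove nothing for prime moduli, and we do not improve the Weyl exponent.
\end{enumerate}

\subsection{Overview of the proof and analogy with decoupling}

In this sketch we ignore factors $q^{O(\delta)}$. By the Chinese remainder theorem, each of our normalized sums has the form $Z=\sqrt q\,\langle u,\bigotimes_{p\mid q}v_p\rangle$. Here $u$ is a fixed unit vector in a tensor product over the primes dividing $q$, and the $v_p$ are independent random vectors. We want $\Prob(|Z|>V)\ll V^{-6}$.

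Write $q=dk$, and let $m_d$ be the average of $|Z|^2$ over the variables attached to $k$. This short second moment plays the role of $S_2$ in \cite{Nu}. We use three facts about it:
$$
|Z|^2\le k\,m_d,\qquad \Ee\big(|Z|^4\mid v_p,\ p\mid d\big)\ll m_d^2,\qquad \operatorname{Var}(m_d)\ll 1/k .
$$
Since $q$ is smooth, we may take $k$ a little smaller than $V^2$. If $|Z|>V$, the first fact forces $m_d$ to lie well above its mean. The other two then give $V^4\Prob(|Z|>V)\ll 1/k\approx V^{-2}$.

This is an arithmetic version of the high--low method of Guth, Solomon and Wang \cite{GSW}. Guth, Maldague and Wang \cite{GMW} used that method to reprove and sharpen the $L^6$ decoupling theorem of Bourgain and Demeter \cite{BD} for the parabola. For us the divisors of $q$ replace their sequence of scales. The role of curvature is played by condition \eqref{adm} below, a weak form of the $2$-design property from quantum information theory \cite{RBSC}.

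For cusp forms, a direct bound for the variance loses a factor $k^{2\theta}$. For $k\le q^{1/2}$ we remove this loss by iterating a symmetry between $d$ and $k$. The symmetry is an elementary form of spectral reciprocity in the sense of \cite{Re,BK}. The range $V>q^{1/4}$ then remains. For Theorem \ref{main} we treat it by a Hal\'asz--Montgomery argument, as in \cite{HB1,Ju,Nu}, with Hecke points in place of Jutila's Farey fractions.

\section{Preliminary results}

We put $y=q^\delta$ and write $A\lessapprox B$ for $A\ll q^{O(\delta)}B$. We may assume that $\delta$ is small and that $q$ is large in terms of $\delta$ and $f$. We may also assume that $q$ is odd, since otherwise there are no primitive characters. If $d\mid q$ and $1\le X\le d$, then $d$ has a divisor in $(X/y,X]$. The norm $\|A\|$ of an operator is its Hilbert--Schmidt norm unless stated otherwise.

\subsection{Random product vectors}

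For each $p\mid q$, let $H_p$ be a Hilbert space of dimension $n_p\in\{p,p+1\}$, and let $v_p\in H_p$ be a random unit vector. We assume that the $v_p$ are independent. We call them \emph{admissible} if
\begin{equation}\label{adm}
\Ee\Big|\langle Av_p,v_p\rangle-\frac{\tr A}{n_p}\Big|^2\le \frac{C}{p^2}\|A\|^2\qquad\text{for all }A\in\End(H_p),
\end{equation}
with an absolute constant $C$. We assume this in the rest of the subsection.

For $d\mid q$ put $H_d=\bigotimes_{p\mid d}H_p$, $n_d=\dim H_d$ and $v_d=\bigotimes_{p\mid d}v_p$. Thus $d\le n_d\ll d^{1+\epsilon}$. For $A\in\End(H_d)$ and $\ell\mid d$, the partial trace $A_\ell\in\End(H_\ell)$ is defined by $\tr(A_\ell B)=\tr(A(B\otimes I))$ for all $B$.

\begin{lem}\label{tensor}
For $A\in\End(H_d)$ we have
$$
\Ee\,\big|n_d\langle Av_d,v_d\rangle\big|^2\ll q^\epsilon\sum_{\ell\mid d}\|A_\ell\|^2 .
$$
\end{lem}

\begin{proof}
Write $n_pv_pv_p^*=I+R_p$. Expanding the tensor product gives
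$$
n_d\langle Av_d,v_d\rangle=\sum_{\ell\mid d}\tr\Big(A_\ell\bigotimes_{p\mid\ell}R_p\Big).
$$
By \eqref{adm}, the linear map $B\mapsto\tr(BR_p)$ from $\End(H_p)$ to $L^2$ has norm $O(1)$. Norms of operators between Hilbert spaces multiply under tensor products. By independence, the term indexed by $\ell$ therefore has $L^2$ norm $\ll q^\epsilon\|A_\ell\|$. The divisor bound completes the proof.
\end{proof}

Now let $u\in H_q$ with $\|u\|\le1$. Put $\rho=uu^*$ and
$$
Z=n_q^{1/2}\langle u,v_q\rangle,\qquad m_d=n_d\langle\rho_dv_d,v_d\rangle\quad(d\mid q).
$$
Since $vv^*\le I$ for a unit vector $v$, we have
\begin{equation}\label{mono}
m_1\le1,\qquad m_q=|Z|^2,\qquad m_d\le n_{d/\ell}\,m_\ell\quad(\ell\mid d).
\end{equation}
Let $q=dk$ and fix $v_d$. There is a vector $w\in H_k$ such that $\langle u,v_d\otimes v\rangle=\langle w,v\rangle$ for all $v\in H_k$, and it satisfies $n_d\|w\|^2=m_d$. Every partial trace of $ww^*$ is positive semidefinite with trace $\|w\|^2$, so its norm is at most $\|w\|^2$. Applying Lemma \ref{tensor} to $ww^*$, we obtain
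\begin{equation}\label{fourth}
\Ee\big(|Z|^4\mid v_d\big)\ll q^\epsilon m_d^2 .
\end{equation}

\begin{prop}\label{highlow}
Let $\sigma\in\End(H_q)$ satisfy $n_d\langle\sigma_dv_d,v_d\rangle\ll q^\epsilon$ for all $d\mid q$ and all values of $v_d$. Then for $V\ge y$,
$$
\Prob(|Z|>V)\ll \frac{q^\epsilon}{V^4}\sum_{\substack{\ell\mid q\\ q/\ell>V^2/y^3}}\|\rho_\ell-\sigma_\ell\|^2 .
$$
\end{prop}

\begin{proof}
We may assume $V^2\le n_q$. Choose a factorization $q=dk$ with $V^2/y^3<k\le V^2/y^2$. If $|Z|>V$, then \eqref{mono} gives $m_d>V^2/n_k>y$. The event $m_d>y$ depends only on $v_d$, so \eqref{fourth} yields
$$
V^4\Prob(|Z|>V)\le\Ee\big(|Z|^4\mathbf 1_{m_d>y}\big)\ll q^\epsilon\,\Ee\big(m_d^2\,\mathbf 1_{m_d>y}\big).
$$
On this event the hypothesis on $\sigma$ gives $m_d\le2n_d|\langle(\rho_d-\sigma_d)v_d,v_d\rangle|$. Now apply Lemma \ref{tensor}, and note that $q/\ell\ge k$ for $\ell\mid d$.
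\end{proof}

\subsection{Three admissible families}

The group $\mathrm{GL}_2(\Zz/d\Zz)$ acts unitarily on the functions on $\Pp^1(\Zz/d\Zz)$ by $\pi(h)v(x)=v(xh)$. We write $\infty=(0:1)$ and call the points $(1:a)$ \emph{affine}. For $\chi$ primitive modulo $d$ and $b\in\Zz/d\Zz$, define a unit vector supported on the affine points by
$$
v_{\chi,b}(1:a)=\varphi(d)^{-1/2}\chi(a-b).
$$
It is the tensor product of the corresponding vectors modulo the primes $p\mid d$. Each local factor is orthogonal to the constant function. The following proposition is proved in Section \ref{sums}.

\begin{prop}\label{families}
Let $p$ be an odd prime. Each of the following satisfies \eqref{adm}, all random choices being uniform.
\begin{enumerate}[(a)]
\item The vector $x\mapsto(p-1)^{-1/2}\chi(x+a)e(bx/p)$ in $\ell^2(\Ff_p)$, where $\chi\ne1$ is fixed and $a,b\in\Ff_p$ are random.
\item The vector $v_{\chi,b}$ in $\ell^2(\Pp^1(\Ff_p))$, where $\chi\neq1$ and $b\in\Ff_p$ are random.
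\item The vector $\pi(\gamma)v_{\chi,0}$ in $\ell^2(\Pp^1(\Ff_p))$, where $\chi\ne1$ is fixed and $\gamma\in\mathrm{SL}_2(\Ff_p)$ is random.
\end{enumerate}
\end{prop}

\subsection{Hecke points}

From now on $H_d=\ell^2(\Pp^1(\Zz/d\Zz))$, except in the proof of Theorem \ref{GL1}. Let $G=\mathrm{PGL}_2^+(\mathbb R)$, give $\Gamma\backslash G$ its invariant probability measure, and put $g_z=\left(\begin{smallmatrix}\Im z&\Re z\\0&1\end{smallmatrix}\right)$. Let $\phi$ be the lift of $f$ to $\Gamma\backslash G$, scaled so that $|\phi|\le1$. Then
$$
\phi(g_z)=\sum_{n\ne0}\frac{\lambda(|n|)}{|n|^{1/2}}W(n\Im z)e(n\Re z),
$$
and $f_\chi(z)$ is the same series with $\chi(n)$ inserted. For $t>0$, the function $W(t)$ is a constant multiple of $t^{\kappa/2}e^{-2\pi t}$ or of $t^{1/2}K_{it_f}(2\pi t)$. We fix $A_0\ge1$ such that $W$ does not vanish on $[A_0,4A_0]$.

For $x\in\Pp^1(\Zz/d\Zz)$, the vectors of $\Zz^2$ whose reduction lies on the line $x$ form a lattice of index $d$. Let the rows of $h_x$ be a positively oriented basis of this lattice. For $x=(1:a)$ we take $h_x=\left(\begin{smallmatrix}1&a\\0&d\end{smallmatrix}\right)$. Define $F_d:G\to H_d$ by
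$$
F_d(g)(x)=\phi(h_xg).
$$
Then $\|F_d(g)\|^2\le n_d$, and $F_d(\gamma g)=\pi(\gamma)F_d(g)$ for $\gamma\in\Gamma$.

Suppose $(d,k)=1$ and $x'\in\Pp^1(\Zz/k\Zz)$. The lattice attached to the pair $(x,x')$ is the lattice attached to $xh_{x'}^{-1}$, multiplied on the right by $h_{x'}$. Hence
\begin{equation}\label{split}
F_{dk}(g)(\,\cdot\,,x')=\pi(h_{x'})^{-1}F_d(h_{x'}g).
\end{equation}
Evaluating a Gauss sum, we also find for primitive $\chi$ modulo $q$ that
\begin{equation}\label{twist}
|\langle F_q(g_z),v_{\chi,b}\rangle|=\Big(\frac q{\varphi(q)}\Big)^{1/2}\Big|f_\chi\Big(\frac{z+b}q\Big)\Big|.
\end{equation}

\section{A short second moment}

For squarefree $dk$, let $\rho_{d,k}(g)\in\End(H_d)$ be the partial trace of $n_{dk}^{-1}F_{dk}(g)F_{dk}(g)^*$. When $dk=q$, this is the operator $\rho_d$ attached to $u=n_q^{-1/2}F_q(g)$.

Let $\mathcal L_d$ be the Hilbert space of functions $\Phi:G\to\End(H_d)$ that satisfy $\Phi(\gamma g)=\pi(\gamma)\Phi(g)\pi(\gamma)^{-1}$ for $\gamma\in\Gamma$ and have $\|\Phi\|\in L^2(\Gamma\backslash G)$. By \eqref{split},
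$$
\rho_{d,k}=T_k\rho_{d,1},\qquad\text{where}\quad T_k\Phi(g)=\frac1{n_k}\sum_{x\in\Pp^1(\Zz/k\Zz)}\pi(h_x)^{-1}\Phi(h_xg)\pi(h_x).
$$
The Hecke operators $T_k$ on $\mathcal L_d$ are multiplicative in $k$.

We first compute the orthogonal projection $\sigma_d$ of $\rho_{d,1}$ onto the constant functions in $\mathcal L_d$. Since $\mathrm{SL}_2(\Ff_p)$ acts doubly transitively on $\Pp^1(\Ff_p)$, these constants are spanned by the operators $J_\ell\otimes I$ with $\ell\mid d$. Here $J_\ell\in\End(H_\ell)$ is the matrix all of whose entries are $1$. In particular, the constants are fixed by $T_k$. As $f$ is a Hecke eigenform,
$$
\int_{\Gamma\backslash G}\tr\big(\rho_{d,1}(g)(J_\ell\otimes I)\big)\,dg=\frac{\ell\lambda(\ell)^2}{n_\ell}\|\phi\|_2^2 .
$$
These traces determine $\sigma_d$, and we find
\begin{equation}\label{sigma}
\sigma_d=\|\phi\|_2^2\bigotimes_{p\mid d}\frac{I+\xi_p(J_p-I)}{p+1},\qquad \xi_p=\frac{\lambda(p)^2}{p+1}-\frac1p .
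\end{equation}
Here $\xi_p\ll p^{-1/2}$ and $\xi_p<1$. Each local factor has trace $1$, so $\sigma_\ell$ is the partial trace of $\sigma_d$ for $\ell\mid d$. Moreover,
\begin{equation}\label{sigmabounds}
\|\sigma_d\|^2\ll d^{\epsilon-1},\qquad n_d\langle\sigma_dv_d,v_d\rangle=\|\phi\|_2^2\prod_{p\mid d}(1-\xi_p)=q^{o(1)}\quad(d\mid q).
\end{equation}
The second formula holds whenever every $v_p$ is orthogonal to the constant function.

Put
$$
D(d,k)=\int_{\Gamma\backslash G}\|\rho_{d,k}(g)-\sigma_d\|^2\,dg .
$$

\begin{prop}\label{variance}
If $dk=q$, then
\begin{equation}\label{var1}
D(d,k)\ll \frac yk\Big(1+\frac kd\Big)^{2\theta}.
\end{equation}
Furthermore, summing over all pairs with $dk$ squarefree,
\begin{equation}\label{var2}
\sum_{dk\le Q}k\,D(d,k)\ll Q^{1+\epsilon}.
\end{equation}
\end{prop}

\begin{proof}
By strong approximation, the matrix entries of an element of $\mathcal L_d$ give functions on $\mathrm{PGL}_2(\mathbb Q)\backslash\mathrm{PGL}_2(\mathbb A)$ of principal level $d$. The constants in $\mathcal L_d$ account for the one-dimensional representations. Their orthogonal complement decomposes into cuspidal and unitary Eisenstein representations $\varpi$ of conductor dividing $d^2$. On each of these, $T_k$ acts by the scalar $k^{1/2}\lambda_\varpi(k)/n_k$. Therefore
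\begin{equation}\label{spectral}
D(d,k)=\frac{k}{n_k^2}\int|\lambda_\varpi(k)|^2\,d\mu_d(\varpi),
\end{equation}
where $\mu_d$ is the spectral measure of $\rho_{d,1}-\sigma_d$. Its total mass is $D(d,1)\le1$.

The function $\rho_{d,1}$ has weight zero. All derivatives of $\phi$ are bounded, so the Laplacian of $\rho_{d,1}$ has norm $O(1)$. Hence $\int(1+|t_\varpi|)\,d\mu_d\ll1$. We also have Iwaniec's bound
$$
\sum_{k\le X}|\lambda_\varpi(k)|^2\ll X\big(Xd(1+|t_\varpi|)\big)^\epsilon ;
$$
see \cite[Proposition 19.6]{DFI}, the Eisenstein case being trivial. It follows that $\sum_{k\le Q/d}kD(d,k)\ll Q^{1+\epsilon}/d$, which proves \eqref{var2}.

For \eqref{var1} we consider all pairs with $dk\mid q$ and use two inequalities. First, \eqref{spectral} gives
\begin{equation}\label{gap}
k\,D(d,k)\ll q^\epsilon(k/k_1)^{2\theta}\,k_1D(d,k_1)\qquad(k_1\mid k).
\end{equation}
Secondly, we may regard $n_{dk}^{-1/2}F_{dk}(g)$ as an $n_d\times n_k$ matrix $M$. Then $\rho_{d,k}=MM^*$, and $\rho_{k,d}$ is the transpose of $M^*M$. These two matrices have the same norm, so
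$$
D(d,k)+\|\sigma_d\|^2=D(k,d)+\|\sigma_k\|^2 .
$$
By \eqref{sigmabounds} this implies
\begin{equation}\label{recip}
D(d,k)\ll q^\epsilon/k+D(k,d).
\end{equation}

We claim that
\begin{equation}\label{claim}
k\,D(d,k)\ll q^\epsilon\qquad\text{if } k=1 \text{ or } d\ge yk .
\end{equation}
The case $k=1$ is clear. Suppose $R=d/k\ge y$. If $k\le R^2$, put $k_1=1$. Otherwise choose $k_1\mid d$ with $k/(yR^2)<k_1\le k/R^2$. In both cases $d/k_1\le R^4$. We apply \eqref{recip}, and then \eqref{gap} to $D(k,d)$. Since $8\theta\le1$, this gives
$$
k\,D(d,k)\ll q^\epsilon\big(1+R^{-1}(d/k_1)^{2\theta}k_1D(k,k_1)\big)\ll q^\epsilon\big(1+k_1D(k,k_1)\big).
$$
The new pair $(k,k_1)$ has either $k_1=1$ or $k/k_1\ge R^2$. The ratio starts at $q^\delta$ or more and cannot exceed $q$. The iteration therefore stops after $O(\log(1/\delta))$ steps, which proves \eqref{claim}.

It remains to treat $d<yk$. Take $k_1=1$ if $d<y$, and otherwise take $k_1\mid k$ with $d/y^2<k_1\le d/y$. Then \eqref{gap} and \eqref{claim} give $kD(d,k)\ll q^\epsilon(y^2k/d)^{2\theta}$. This proves \eqref{var1}.
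\end{proof}

\subsection{The second moment on sparse sets}\label{sparse}

In this subsection we use family (b) of Proposition \ref{families}. Let $\Omega_d$ be the set of pairs $s=(\chi,b)$ with $\chi$ primitive modulo $d$ and $b\in\Zz/d\Zz$. Then $\Omega_d=\prod_{p\mid d}\Omega_p$ and $|\Omega_d|\gg d^{2-\epsilon}$.

Fix $z\in\Hh$ with $Y=\Im z\ge1/y$. Let $u$ agree with $n_q^{-1/2}F_q(g_z)$ at the affine points and vanish elsewhere. We still have $Z=\langle F_q(g_z),v_s\rangle$. For $q=dk$ and $s\in\Omega_d$, formula \eqref{split} gives
\begin{equation}\label{md}
m_d(s)=\frac1{n_k}\sum_{0\le a<k}\big|\langle F_d(g_{z_a}),\pi(h_a)v_s\rangle\big|^2,
\qquad h_a=\begin{pmatrix}1&a\\0&k\end{pmatrix},\quad z_a=\frac{z+a}k .
\end{equation}
We call $\mathcal S\subset\Omega_d$ \emph{sparse} if, for every $\ell\mid d$, each fibre of the projection $\mathcal S\to\Omega_\ell$ has at most $(d/\ell)^{1/2}$ elements.

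\begin{prop}\label{sieve}
If $\mathcal S\subset\Omega_d$ is sparse, then
$$
\sum_{s\in\mathcal S}m_d(s)\ll q^\epsilon y\Big(\frac{dY}k+d^{1/2}|\mathcal S|\Big).
$$
\end{prop}

\begin{proof}
By \eqref{md} and duality, there are coefficients with $\sum|c_{s,a}|^2=1$ such that
$$
n_k\sum_{s\in\mathcal S}m_d(s)=\Big|\sum_a\langle F_d(g_{z_a}),w_a\rangle\Big|^2,\qquad w_a=\sum_{s\in\mathcal S}c_{s,a}\pi(h_a)v_s .
$$
By a theorem of Harish-Chandra \cite[Theorem 1]{HC}, there is $\Xi\in C_c^\infty(G)$ with $\phi(g)=\int_G\phi(g')\Xi(g^{-1}g')\,dg'$. The same identity then holds for $F_d$. Folding the integral, we obtain
$$
\sum_a\langle F_d(g_{z_a}),w_a\rangle=\int_{\Gamma\backslash G}\Big\langle F_d(g),\ \sum_a\sum_{\gamma\in\Gamma/\pm1}\overline{\Xi(g_{z_a}^{-1}\gamma g)}\,\pi(\gamma)^{-1}w_a\Big\rangle\,dg .
$$
We apply Cauchy--Schwarz with $\|F_d\|^2\le n_d$, unfold, and use $2|c_{s,a}c_{s',a'}|\le|c_{s,a}|^2+|c_{s',a'}|^2$. The result is
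\begin{equation}\label{schur}
\sum_{s\in\mathcal S}m_d(s)\ll\frac{n_d}{n_k}\max_{s,a}\Sigma(s,a),
\end{equation}
where
$$
\Sigma(s,a)=\sum_{\substack{a',\gamma\\ \operatorname{dist}(\gamma^{-1}z_a,z_{a'})\ll1}}\ \sum_{s'\in\mathcal S}|\langle v_s,\pi(\beta)v_{s'}\rangle|,
\qquad \beta=h_a^{-1}\gamma h_{a'}\in\mathrm{GL}_2(\Zz/d\Zz).
$$

The inner product factors over the primes $p\mid d$. Write $s=(\chi,b)$ and $s'=(\chi',b')$. The local factor is $(p-1)^{-1}\sum_x\chi(R(x))\overline{\chi'}(R'(x))$, where $R$ and $R'$ are rational functions of degree one. The zero and pole of $R$ are $(1:b)$ and $\infty$. Those of $R'$ are $(1:b')\beta^{-1}$ and $\infty\beta^{-1}$. By Weil's bound the local factor is $O(p^{-1/2})$, unless one of the following holds at $p$:
\begin{align*}
&\infty\beta^{-1}=\infty, &&(1:b')=(1:b)\beta, &&\chi'=\chi;\\
&\infty\beta^{-1}=(1:b), &&(1:b')=\infty\beta, &&\chi'=\overline\chi .
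\end{align*}
Let $\ell$ be the product of these exceptional primes. The inner product is then $\ll q^\epsilon(\ell/d)^{1/2}$.

At a cost of $q^\epsilon$, we fix $\ell$ and fix which alternative holds at each $p\mid\ell$. Let $(c_1,c_2)$ be the bottom row of $\gamma^{-1}$. Since $\infty\beta^{-1}=(c_1:c_2)h_a$, the point $(c_1:c_2)$ modulo $\ell$ is prescribed by $s$ and $a$. Thus the primitive vector $(c_1,c_2)$ lies in a fixed lattice of index $\ell$.

The points $z_a$ and $z_{a'}$ both have height $Y/k$, so the distance condition gives $|c_1z_a+c_2|\ll1$. This describes an ellipse of area $\ll k/Y$ centred at the origin. Either the lattice points in the ellipse are collinear, in which case at most two are primitive, or their number is $\ll k/(\ell Y)$. Once $(c_1,c_2)$ is known, $\gamma^{-1}z_a$ is determined up to an integer translation. This leaves $\ll1+Y$ choices for $(\gamma,a')$. Finally, these data determine the image of $s'$ in $\Omega_\ell$. As $\mathcal S$ is sparse and $1+Y\le2yY$, we conclude that
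\begin{align*}
\Sigma(s,a)&\ll q^\epsilon\sum_{\ell\mid d}(1+Y)\Big(1+\frac k{\ell Y}\Big)\Big(\frac\ell d\Big)^{1/2}\min\Big(|\mathcal S|,\Big(\frac d\ell\Big)^{1/2}\Big)\\
&\ll q^\epsilon y\big(Y+kd^{-1/2}|\mathcal S|\big).
\end{align*}
Inserting this in \eqref{schur} proves the proposition.
\end{proof}

We can now control the largest values of $Z$ with no reference to $\theta$. Let $\omega(d)$ be the number of prime factors of $d$, and put
$$
M(d)=y^2\,8^{\omega(d)}d^{1/2}.
$$

\begin{prop}\label{top}
For $s$ uniform in $\Omega_q$ we have $\Ee\big(|Z|^6\mathbf 1_{|Z|^2>M(q)}\big)\lessapprox Y$.
\end{prop}

\begin{proof}
For $d\mid q$, let $\mathcal S_d$ be the set of $s\in\Omega_d$ such that $m_d(s)>M(d)$, while $m_\ell(s)\le M(\ell)$ for every proper divisor $\ell$ of $d$. The set $\mathcal S_1$ is empty. Every $s\in\Omega_q$ with $|Z|^2>M(q)$ projects into some $\mathcal S_d$.

We first show that $\mathcal S_d$ is sparse. If not, let $\ell$ be the largest divisor of $d$ for which the condition fails, and put $j=d/\ell$. Then $j>1$. Inside an offending fibre choose a set $\mathcal T$ with $j^{1/2}<|\mathcal T|\le2j^{1/2}$. We regard $\mathcal T$ as a subset of $\Omega_j$.

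By the choice of $\ell$, for each $i\mid j$ at most $2(j/i)^{1/2}$ elements of $\mathcal T$ have a given image in $\Omega_i$. For distinct $s,s'\in\Omega_p$, the evaluation of Jacobi sums gives $|\langle v_s,v_{s'}\rangle|\le2p^{-1/2}$. So in each row of the Gram matrix of $(v_s)_{s\in\mathcal T}$, the absolute values sum to at most $2\sum_{i\mid j}2^{\omega(j/i)}=2\cdot3^{\omega(j)}$. It follows that $\sum_{s\in\mathcal T}v_sv_s^*\le2\cdot3^{\omega(j)}I$ on $H_j$. Using $n_j\le(4/3)^{\omega(j)}j$, we obtain
$$
j^{1/2}M(d)<\sum_{s\in\mathcal T}m_d(s)\le2\cdot3^{\omega(j)}n_jM(\ell)\le8^{\omega(j)}jM(\ell)=j^{1/2}M(d),
$$
a contradiction.

Now write $q=dk$ and apply Proposition \ref{sieve} to $\mathcal S_d$. Since $m_d>y^2d^{1/2}$ on this set, the second term is absorbed by the left-hand side. Hence
$$
|\mathcal S_d|\ll Yd^{1/2}/k .
$$
Take any prime $p\mid d$. On $\mathcal S_d$, \eqref{mono} gives $m_d\le(p+1)M(d/p)\lessapprox d^{1/2}$, and therefore $|Z|^2\le n_km_d\lessapprox kd^{1/2}$. By \eqref{fourth}, the elements of $\Omega_q$ lying above $\mathcal S_d$ contribute
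$$
\lessapprox kd^{1/2}\cdot d\cdot\frac{|\mathcal S_d|}{|\Omega_d|}\lessapprox Y
$$
to $\Ee|Z|^6$. Summing over $d\mid q$ finishes the proof.
\end{proof}

\section{Proofs of the theorems}

\subsection{Proof of Theorem \ref{GL1}}

We may assume that $N$ is an integer. Take $H_q=\ell^2(\Zz/q\Zz)$, family (a) with $\overline\chi$ in place of $\chi$, $u=N^{-1/2}\mathbf 1_{[1,N]}$ and $\sigma=I/q$. Up to the factor $(q/\varphi(q))^{1/2}$, the variable $Z$ is $N^{-1/2}$ times the sum in the theorem.

Let $q=\ell k$. The operators $u(n)\mapsto u(n+hk)e(jn/\ell)$, with $h,j$ modulo $\ell$, act only on the factor $H_\ell$. They form an orthogonal basis of $\End(H_\ell)$, and each has norm $\ell^{1/2}$. Summing geometric series, we get
\begin{align*}
\|\rho_\ell-\sigma_\ell\|^2&=\frac1\ell\sum_{(h,j)\ne(0,0)}\Big|\sum_{n\bmod q}u(n+hk)\,u(n)\,e\Big(\frac{jn}\ell\Big)\Big|^2\\
&\ll\frac1\ell\Big(\frac Nk+\frac\ell N+\frac Nk\cdot\frac\ell N\Big)=\frac Nq+\frac1N+\frac1k .
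\end{align*}
The trivial bound and the P\'olya--Vinogradov method give $|Z|^2\ll q^\epsilon\min(N,q/N)$. So $N/q+1/N\ll q^\epsilon V^{-2}$ whenever the event $|Z|>V$ can occur. Proposition \ref{highlow} now gives $\Prob(|Z|>V)\lessapprox V^{-6}$ for $V\ge y$. Summing over dyadic $V\le q^{1/2}$ proves the theorem. \qed

\subsection{Proof of Theorem \ref{Lr}}

Let the $v_p$ be either family (b) or family (c), and put $Z(z)=\langle F_q(g_z),v_q\rangle$. By \eqref{sigmabounds}, Proposition \ref{highlow} applies with $u=n_q^{-1/2}F_q(g_z)$ and the operator $\sigma_q$ of \eqref{sigma}. For every $z\in\Hh$ and $V\ge y$, it gives
\begin{equation}\label{tail}
\Prob(|Z(z)|>V)\ll \frac{q^\epsilon B_V(z)}{V^{4}},\qquad
B_V(z)=\sum_{\substack{dk=q\\ k>V^2/y^3}}\|\rho_{d,k}(g_z)-\sigma_d\|^2 .
\end{equation}
The function $B_V$ is $\Gamma$-invariant. Since $k^{-1}(1+k^2/q)^{2\theta}$ decreases with $k$, \eqref{var1} yields
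\begin{equation}\label{meanB}
\int_{\Gamma\backslash\Hh}B_V\lessapprox V^{-2}\big(1+V^4/q\big)^{2\theta}.
\end{equation}

Now take family (c), and choose $z$ at random in a fundamental domain for $\Gamma$, according to the hyperbolic probability measure. We have $\langle F_q(\gamma g),v_{\chi,0}\rangle=\langle F_q(g),\pi(\gamma)^{-1}v_{\chi,0}\rangle$, and $\Gamma$ maps onto $\prod_{p\mid q}\mathrm{SL}_2(\Ff_p)$. By \eqref{twist}, $|Z|$ therefore has the distribution of $(q/\varphi(q))^{1/2}|f_\chi(z/q)|$ on $\Gamma(q)\backslash\Hh$. Such a distribution is unchanged by conjugating the group or passing to a subgroup of finite index. Hence
$$
\frac{\|f_\chi\|_r}{\|f_\chi\|_2}=\frac{(\Ee|Z|^r)^{1/r}}{(\Ee|Z|^2)^{1/2}},
\qquad
\Ee|Z|^2=n_q\langle\sigma_qv_{\chi,0},v_{\chi,0}\rangle=q^{o(1)} .
$$

We always have $|Z|^2\le n_q$, so only $V^2\ll q^{1+\epsilon}$ matters. In this range \eqref{tail} and \eqref{meanB} give $\Prob(|Z|>V)\lessapprox V^{-6+4\theta}$. Dyadic summation proves (a).

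By \eqref{var2}, all but $O(Q^{1-\delta/2})$ squarefree $q\le Q$ satisfy $D(d,k)\le q^\delta/k$ for every factorization $q=dk$. This condition does not involve $\chi$. For such $q$, \eqref{meanB} holds with $\theta=0$, and (b) follows. \qed

\subsection{Proof of Theorem \ref{main} and Corollary \ref{corL}}

Take family (b). For $Y\ge1/y$, let $\mathcal R$ be the region $0\le\Re z\le1$, $Y\le\Im z\le2Y$. Its hyperbolic area is $\asymp1/Y$. Each $\Gamma$-orbit meets it in $\ll1+1/Y\ll y$ points \cite[Lemma 2.10]{Iw}. So the average of $B_V$ over $\mathcal R$ is $\ll yY\int_{\Gamma\backslash\Hh}B_V$.

For $y\le V\le M(q)^{1/2}$ we have $1+V^4/q\lessapprox1$. By \eqref{tail} and \eqref{meanB}, the average of $\Prob(|Z(z)|>V)$ over $\mathcal R$ is then $\lessapprox YV^{-6}$. Larger values of $Z$ are covered by Proposition \ref{top}. Altogether, the average of $\Ee|Z(z)|^6$ over $\mathcal R$ is $\lessapprox Y$.

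As $\Re z$ runs over $[0,1]$ and $b$ runs over the residues modulo $q$, the number $(\Re z+b)/q$ runs over $[0,1]$. By \eqref{twist}, there is therefore some $t\in[Y,2Y]$ such that
\begin{equation}\label{horocycle}
\sideset{}{^*}\sum_{\chi\bmod q}\int_0^1|f_\chi(\alpha+it/q)|^6\,d\alpha\lessapprox qY .
\end{equation}

Let $1\le N\le q^{1+\delta}$ and choose $Y=A_0q/N$. For $N\le n\le2N$ we have $nt/q\in[A_0,4A_0]$. On this range the function $n^{1/2}/W(nt/q)$ has size and total variation $O(N^{1/2})$. Restricting a Fourier series to a subinterval of these frequencies is convolution with a Dirichlet kernel, which costs a factor $O(\log q)$ in the $L^6$ norm. By partial summation, \eqref{horocycle} thus gives
$$
\sideset{}{^*}\sum_{\chi\bmod q}\int_0^1\Big|\sum_{N\le n<N'}\lambda(n)\chi(n)e(n\alpha)\Big|^6d\alpha\lessapprox N^3qY\ll q^2N^2
$$
for every $N'\le2N$. A dyadic decomposition and Minkowski's inequality prove Theorem \ref{main}.

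A trigonometric polynomial $P$ of degree $N$ satisfies $\sup|P|^6\ll N\int_0^1|P|^6$. This gives the first bound of Corollary \ref{corL}. By the approximate functional equation and partial summation,
$$
L(1/2,f\otimes\chi)\ll1+\int_1^{q^{1+\delta}}\Big|\sum_{n\le N}\lambda(n)\chi(n)\Big|\frac{dN}{N^{3/2}} .
$$
The second bound follows from the first by Minkowski's inequality. \qed

\section{Bounds on complete exponential sums}\label{sums}

It remains to prove Proposition \ref{families}. Only part (c), which is not used for Theorem \ref{main}, needs more than Weil's bound.

\subsection*{Family (a)}
Let $U_{h,j}v(x)=v(x+h)e(jx/p)$ and write $A=\sum_{h,j}\alpha_{h,j}U_{h,j}$. Then $\alpha_{0,0}=\tr A/p$ and $\|A\|^2=p\sum|\alpha_{h,j}|^2$. For the vector $v$ with parameters $a,b$, we have
$$
\langle U_{h,j}v,v\rangle=\frac{e((bh-aj)/p)}{p-1}\sum_{x\in\Ff_p}\chi(x+h)\overline\chi(x)e\Big(\frac{jx}p\Big).
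$$
The last sum is $p^{1/2}K_\chi(j,h)$ in the notation of \cite{Nu}. By Weil's bound it is $O(p^{1/2})$ for $(h,j)\ne(0,0)$. Orthogonality in $(a,b)$ now gives \eqref{adm}.

\subsection*{Family (b)}
We use the orthonormal basis formed by $\delta_\infty$ and the normalized additive characters of the affine line. The coordinates of $v_{\chi,b}$ at $\delta_\infty$ and at the trivial character vanish. Up to a common factor of modulus one, the others are $(p-1)^{-1/2}\overline\chi(n)e(-bn/p)$ for $n\in\Ff_p^\times$.

By Cauchy--Schwarz, the diagonal entries of $A$ contribute $O(\|A\|/p)$ to the expression inside the absolute value in \eqref{adm}. The other entries contribute
$$
\frac1{p-1}\sum_{\substack{m,n\in\Ff_p^\times\\ m\ne n}}A_{mn}\,\chi(m/n)\,e\Big(\frac{b(m-n)}p\Big).
$$
The pair $(m/n,m-n)$ determines $(m,n)$. By positivity we may add the trivial character to the average, and orthogonality then gives \eqref{adm}.

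\subsection*{Family (c)}
Let $v=v_{\chi,0}$ and $\mathsf G=\mathrm{PGL}_2(\Ff_p)$, and let $\mathsf T$ be the diagonal torus. Since $v$ is an eigenvector of $\mathsf T$, we may average over $\gamma\in\mathsf G$ instead of $\mathrm{SL}_2(\Ff_p)$. We use the basis of point masses. The diagonal entries of $A$ again contribute $O(\|A\|/p)$.

Every ordered pair of distinct points has the form $(x,x')=((1:0)h,(0:1)h)$ for exactly $p-1$ elements $h\in\mathsf G$. For such a pair,
$$
v(x)\overline{v(x')}=B(h):=\frac1{p-1}\chi\Big(\frac{h_{12}h_{21}}{h_{11}h_{22}}\Big),
$$
with $B(h)=0$ if some entry of $h$ vanishes. Put $\tilde A(h)=A(x',x)$, so that $\sum_h|\tilde A(h)|^2\le(p-1)\|A\|^2$. The off-diagonal part of $\langle A\pi(\gamma)v,\pi(\gamma)v\rangle$ is the convolution
$$
\frac1{p-1}\sum_{h\in\mathsf G}\tilde A(h)B(h\gamma).
$$
By Plancherel's formula on $\mathsf G$, its mean square is $\ll p^{-4}\|A\|^2\max_\tau\|\tau(B)\|_{\mathrm{op}}^2$. Here $\tau$ runs over the irreducible representations of $\mathsf G$, and $\tau(B)=\sum_hB(h)\tau(h)$. It therefore suffices to prove
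\begin{equation}\label{opnorm}
\|\tau(B)\|_{\mathrm{op}}\ll p .
\end{equation}
As $B$ is bi-invariant under $\mathsf T$, only the $\mathsf T$-fixed vectors of $\tau$ matter.

For the permutation representation $\pi$, the fixed vectors are spanned by $\delta_{(1:0)}$, $\delta_\infty$ and the constant function. We have $B(h^{-1})=B(h)$ and $\sum_xv(x)=0$. It follows that $\pi(B)$ maps each of the two point masses to $-(p-1)|v|^2$, and multiplies the constant function by $-(p-1)$. So \eqref{opnorm} holds for the constituents of $\pi$.

Every other irreducible representation occurs in a principal series or cuspidal representation $\tau_\eta$. Here $E$ is $\Ff_p\times\Ff_p$ or $\Ff_{p^2}$, and $\eta$ is a nontrivial character of the group of elements of norm one in $E$. For non-scalar $h$, the character table of $\mathsf G$ gives
$$
\tr\tau_\eta(h)=\pm\sum_{\substack{z\in E\\ z+\bar z=\tr h,\ z\bar z=\det h}}\eta(z/\bar z),
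$$
where the sign depends only on $E$. This formula shows that the $\mathsf T$-fixed vectors of $\tau_\eta$ form a line. Hence $\|\tau_\eta(B)\|_{\mathrm{op}}=|\tr\tau_\eta(B)|$.

Normalize $h_{11}=1$. For given $z$ we then have $h_{22}=z+\bar z-1$ and $h_{12}h_{21}=-(1-z)(1-\bar z)$. Therefore
$$
\tr\tau_\eta(B)=\pm\sum_{z\in E^\times}\eta(z/\bar z)\,\chi\big((1-z)(1-\bar z)\big)\,\overline\chi(1-z-\bar z).
$$
For split $E$, this sum is of the kind studied by Conrey and Iwaniec \cite{CI} and by Petrow and Young \cite{PY}. We treat the two choices of $E$ together.

Over $\overline{\Ff}_p$ we may use $z$ and $w=\bar z$ as coordinates. The summand is the trace function of a tame rank one sheaf $\mathcal F$ of weight zero. It is lisse on the complement $U\subset\Pp^2$ of the six lines
$$
z=0,\qquad w=0,\qquad z=1,\qquad w=1,\qquad z+w=1,\qquad\text{the line at infinity}.
$$
The monodromy characters along these lines are $\eta,\overline\eta,\chi,\chi,\overline\chi,\overline\chi$ respectively.

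The arrangement has four triple points, namely $(0,1)$, $(1,0)$ and two points at infinity. Blowing them up gives a compactification $j:U\hookrightarrow X$ whose boundary has normal crossings. The monodromy along an exceptional curve is the product of the monodromies along the three lines through the point. In each case it equals $\eta$ or $\overline\eta$.

So the monodromy is nontrivial along every boundary component, and hence $j_!\mathcal F=Rj_*\mathcal F$. Thus $H^i_c(U,\mathcal F)=H^i(U,\mathcal F)$. Since $U$ is a smooth affine surface, Artin's vanishing theorem and Poincar\'e duality show that these groups vanish for $i\ne2$. By tameness, the dimension of $H^2_c(U,\mathcal F)$ is the Euler characteristic of $U$, which is $2$. By Deligne's theorem \cite{De}, the eigenvalues of Frobenius on this space have modulus at most $p$. We conclude that $|\tr\tau_\eta(B)|\le2p$. This proves \eqref{opnorm}, and with it Proposition \ref{families}. \qed

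\begin{thebibliography}{99}

\bibitem{Ba} W. D. Banks, \emph{The Alp\"oge--Claude proof of the Riemann hypothesis}, arXiv:2612.09198.

\bibitem{BK} V. Blomer and R. Khan, \emph{Twisted moments of $L$-functions and spectral reciprocity}, Duke Math. J. 168 (2019).

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).

\bibitem{BuK} J. Buttcane and R. Khan, \emph{$L^4$-norms of Hecke newforms of large level}, Math. Ann. 362 (2015).

\bibitem{CI} J. B. Conrey and H. Iwaniec, \emph{The cubic moment of central values of automorphic $L$-functions}, Ann. of Math. 151 (2000).

\bibitem{dFP} A. de Faveri and M. Pandey, \emph{The sixth moment of the Riemann zeta function}, arXiv:2610.01035.

\bibitem{De} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980).

\bibitem{DFI} W. Duke, J. B. Friedlander and H. Iwaniec, \emph{The subconvexity problem for Artin $L$-functions}, Invent. Math. 149 (2002).

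\bibitem{GMW} L. Guth, D. Maldague and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. 26 (2024).

\bibitem{GSW} L. Guth, N. Solomon and H. Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. 29 (2019).

\bibitem{HC} Harish-Chandra, \emph{Discrete series for semisimple Lie groups. II}, Acta Math. 116 (1966).

\bibitem{HB1} D. R. Heath-Brown, \emph{The twelfth power moment of the Riemann zeta-function}, Quart. J. Math. 29 (1978).

\bibitem{HB2} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. 47 (1978).

\bibitem{HK} P. Humphries and R. Khan, \emph{On the random wave conjecture for dihedral Maa{\ss} forms}, Geom. Funct. Anal. 30 (2020).

\bibitem{Iw} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.

\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

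\bibitem{Ju} M. Jutila, \emph{Lectures on a method in the theory of exponential sums}, Tata Inst. Lectures 80, Springer, 1987.

\bibitem{KS} H. Kim and P. Sarnak, \emph{Refined estimates towards the Ramanujan and Selberg conjectures}, Appendix 2 to H. Kim, J. Amer. Math. Soc. 16 (2003).

\bibitem{MZ} X. Miao and H. Zhang, \emph{Sixth and twelfth moments of Dirichlet $L$-functions in prime power moduli}, arXiv:2611.24820.

\bibitem{MW} D. Mili\'cevi\'c and D. White, \emph{Twelfth moment of Dirichlet $L$-functions to prime power moduli}, Ann. Sc. Norm. Super. Pisa 22 (2021).

\bibitem{Nu} R. M. Nunes, \emph{The twelfth moment of Dirichlet $L$-functions with smooth moduli}, Int. Math. Res. Not. (2021).

\bibitem{PY} I. Petrow and M. P. Young, \emph{The Weyl bound for Dirichlet $L$-functions of cube-free conductor}, Ann. of Math. 192 (2020).

\bibitem{RBSC} J. M. Renes, R. Blume-Kohout, A. J. Scott and C. M. Caves, \emph{Symmetric informationally complete quantum measurements}, J. Math. Phys. 45 (2004).

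\bibitem{Re} A. Reznikov, \emph{Rankin--Selberg without unfolding and bounds for spherical Fourier coefficients of Maass forms}, J. Amer. Math. Soc. 21 (2008).

\end{thebibliography}

\end{document}
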